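\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{uniq}{Uniqueness theorem}
\newcommand{\CC}{\mathbb C}
\newcommand{\UU}{\mathbb U}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ev}{\mathbf E}
\newcommand{\pr}{\mathbf P}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ard}{around}
\DeclareMathOperator{\acr}{across}

\title{The Ginibre characteristic polynomial and the Liouville quantum gravity metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
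Let $p_n$ be the characteristic polynomial of an $n\times n$ complex Ginibre matrix, and measure the length of a path by integrating a power of $|p_n|$, suitably normalized, along it. We prove that in the bulk of the spectrum the resulting distance, multiplied by an exact power of $n$, converges to the $\gamma$-Liouville quantum gravity metric of the limiting Gaussian free field. Every $\gamma\in(0,2)$ arises in this way. For $|p_n|^{1/\sqrt3}$ the distances are of order $n^{-1/12}$ and the limit has the local geometry of the Brownian map.
\end{abstract}

\section{Introduction}

Take an $n\times n$ matrix of independent centered complex Gaussians with variance $1/n$, and let $p_n$ be its characteristic polynomial. The zeros of $p_n$ fill the unit disk $\UU$. Rider and Vir\'ag \cite{RV} proved that
\[
h_n(z)=\sqrt2\,\bigl(\log|p_n(z)|-\ev\log|p_n(z)|\bigr)
\]
converges to a Gaussian free field. Inside $\UU$ the limit $h$ has covariance $-\log|z-w|$, so it is the restriction of the whole-plane free field with average zero on the unit circle.

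A free field carries a random geometry, Liouville quantum gravity (LQG). For $\gamma\in(0,2)$ this consists of an area measure, formally $e^{\gamma h}d^2z$, and a metric $D_h$, formally given by the length element $e^{\xi h}|dz|$. Here and throughout
\[
\xi=\gamma/d_\gamma<1,\qquad Q=2/\gamma+\gamma/2>2,
\]
where $d_\gamma>2$ is the dimension exponent of \cite{DGdim}. The metric was constructed by Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} and by Gwynne and Miller \cite{GM}.

For the polynomial the length element needs no regularization, since $e^{\xi h_n}$ is a deterministic function times $|p_n|^{\sqrt2\xi}$. Our main theorem says that it produces the same geometry.

\begin{theorem}[The Liouville metric limit]\label{main}
For each $\gamma\in(0,2)$ there is a constant $\lambda\in(0,\infty)$ with the following property. Fix $0<r<1$ and put
\[
\mathsf d_n(z,w)=\inf_P\int_Pe^{\xi h_n(x)}\,|dx|,
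\]
the infimum being over rectifiable paths from $z$ to $w$ in $r\UU$. Then, as $n\to\infty$,
\[
\bigl(h_n,\;n^{(1-\xi Q)/2}\,\mathsf d_n\bigr)\;\Rightarrow\;\bigl(h,\;\lambda D_h(\cdot,\cdot\,;r\UU)\bigr),
\]
where $D_h(\cdot,\cdot\,;r\UU)$ is the $\gamma$-LQG distance along paths in $r\UU$. The fields converge as distributions on $\UU$, and the metrics locally uniformly on $r\UU\times r\UU$.
\end{theorem}

The normalization is a pure power, with no slowly varying factor. It is explicit for $\gamma=\sqrt{8/3}$, where $d_\gamma=4$. In that case $D_h$ is a multiple of the metric of Miller and Sheffield \cite{MS}, under which the quantum sphere is the Brownian map (see \cite{GM}).

\begin{corollary}[Brownian geometry from a random matrix]\label{brown}
The distance in $r\UU$ defined by the length element
\[
n^{1/12}\,\Bigl(|p_n(z)|\,e^{n(1-|z|^2)/2}\Bigr)^{1/\sqrt3}\,|dz|
\]
converges in law, locally uniformly, to a constant multiple of the Miller--Sheffield metric of $h$ in $r\UU$.
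\end{corollary}

Both statements come from one about the infinite Ginibre ensemble $X$, the stationary point process of intensity $1/\pi$ seen on magnifying the spectrum by $\sqrt n$. Define its noise by
\[
\NN(f)=-\sqrt2\,\Bigl(\sum_{x\in X}f(x)-\frac1\pi\int f\Bigr),\qquad \NN_R(f)=\NN\bigl(f(\cdot/R)\bigr).
\]
The Gaussian counterpart is $\WW(f)=(h,f)_\nabla$, where $h$ is a whole-plane free field and $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$. Its variance is $(f,f)_\nabla$.

Fix a smooth radial probability density $\rho$ supported in $\UU$, and set $\rho_s=s^{-2}\rho(\cdot/s)$ and $k_s=\rho_s*\log|\cdot|-\log|\cdot|$. The function $k_s$ is nonnegative and vanishes outside $s\UU$. The fields with all scales above $s$ removed are
\[
H^s(z)=\NN\bigl(k_s(\cdot-z)\bigr),\qquad h^s=h-h*\rho_s .
\]
As a distribution, $h^s$ is given by the first formula with $\WW$ in place of $\NN$.

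\begin{theorem}[The metric of the infinite ensemble]\label{infinite}
Let $d_R(z,w)=R^{-\xi Q}\inf_P\int_Pe^{\xi H^R(x)}|dx|$, the infimum being over paths from $Rz$ to $Rw$. There is a constant $\lambda\in(0,\infty)$ such that
\[
(\NN_R,d_R)\Rightarrow(\WW,\lambda D_{h^1})\qquad\text{as }R\to\infty,
\]
with the metrics converging locally uniformly on $\CC\times\CC$.
\end{theorem}

The proof uses $X$ only through stationarity and the estimates \eqref{laplace}, \eqref{var}, \eqref{mix} and \eqref{entropy} below. Theorem \ref{infinite} therefore holds for any stationary point process that satisfies them, with a constant $\lambda$ depending on the process. We do not treat paths that reach the edge of the spectrum, or powers of $|p_n|$ beyond the range $\gamma<2$.

The free field limit of \cite{RV} has been extended to normal matrices \cite{AHM}, to Coulomb gases \cite{LS,BBNY} and to matrices with independent entries \cite{CES}. Much later work asks which nonlinear features of the free field are already present in $p_n$. The maximum is studied in \cite{La,LLZ}. Powers of $|p_n|$ converge to the LQG area measure by \cite{BDHK}; see \cite{CL,CFG} for independent entries and the critical case, and \cite{BF} for an earlier result on unitary Brownian motion. Theorem \ref{main} supplies the metric half of the geometry. As far as we know, no random matrix model had been shown to converge to the LQG metric for any $\gamma$.

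\bigskip

{\bf Methods.} The area measure can be reached through joint moments of $|p_n|$. A distance is an infimum over paths, and has no such formulas. The tightness proof in the Gaussian case \cite{DDDF} uses positive association and the conformal invariance of white noise, and neither is available here. Nor can $h_n$ simply be replaced by a Gaussian field, since its behavior between neighboring eigenvalues enters every length at leading order.

We compare the Ginibre metric with $D_h$ one scale at a time. First, an LQG distance is predicted, with polynomial accuracy, by polynomially many linear statistics of the noise. The predictor can be evaluated on the eigenvalues, so that ``Ginibre distances here are at most $\Lambda$ times LQG distances'' becomes a local event for $X$ alone. Second, if this event is likely at one scale, then it is more likely at a much larger scale, with $\Lambda$ increased by a factor very close to one. That factor does not depend on $\Lambda$. The induction can therefore start from a huge $\Lambda$, for which there is nothing to prove. The reverse inequality is handled in the same way.

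To identify a subsequential limit we must know how it reacts when a function is added to the field. A small displacement of the eigenvalues adds such a function. We show that its entropy cost is asymptotically the Cameron--Martin cost, so that no entropy is left to change the conditional law of the metric. The uniqueness theorem of \cite{GM} then applies. Restarting the induction from a subsequential limit shows that $\lambda$ does not depend on the subsequence.

Several ideas are borrowed. Ding and Gwynne compared an approximating Gaussian metric with $D_h$ across scales in \cite{DGconst}, and used short loops around points of a path in \cite{DGreg}. Variance bounds in terms of the spread of a geodesic appear in \cite{DDDF,GMloc}. The displacement is the transport map of \cite{LS}. Recognizing a limit by its behavior under shifts recalls Shamov's approach to the area measure \cite{Sh}, and an induction that tolerates one bad cluster is standard in multiscale analysis \cite{DK}.

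Sections \ref{sec:noise} and \ref{sec:lqg} collect what we need about the noise and about $D_h$. The induction is carried out in Section \ref{sec:ind} and gives tightness in Section \ref{sec:tight}. Limits are identified in Section \ref{sec:ident}, and the theorems are proved in Section \ref{sec:end}.

\section{The noise of the infinite ensemble}\label{sec:noise}

We write $B(z,r)$ and $A(z;a,b)$ for open disks and annuli. Constants $c,C$ may depend on $\gamma$ and $\rho$. Random distributions are viewed in $H^{-4}_{\rm loc}$. A \emph{test function} is a compactly supported Lipschitz function whose second derivatives are finite measures, of total variation $\|D^2f\|$. The form $(\cdot,\cdot)_\nabla$ is extended bilinearly to complex functions.

The process $X$ is determinantal. Its kernel $K(z,w)=\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$ defines an orthogonal projection $\Pi$ on $L^2(\CC)$, and $|K(z,w)|=\pi^{-1}e^{-|z-w|^2/2}$. The first lemma is a quantitative form of the bulk part of \cite{RV}. Its proof is a commutator expansion in the spirit of \cite{BD}.

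\begin{lemma}
There is $c>0$ such that every complex test function with $\|\nabla f\|_\infty\le c$ satisfies
\begin{equation}\label{laplace}
\ev e^{\NN(f)}=\exp\Bigl\{\tfrac12(f,f)_\nabla+O\Bigl(\|\nabla f\|_\infty\bigl(\|\nabla f\|_2^2+\|D^2f\|\bigr)\Bigr)\Bigr\}.
\end{equation}
For every real test function,
\begin{equation}\label{var}
\Var\NN(f)\le C\|\nabla f\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\|\nabla f\|_\infty$ and $u=e^{tf}$, with $0\le t\le1$. Then $\ev e^{t\sum f(x)}=\det M$, where $M=1+(u-1)\Pi$. The operator $E=u\Pi u^{-1}-\Pi$ has kernel $(e^{t(f(z)-f(w))}-1)K(z,w)$. Schur's test and the bound $\|f(\cdot+y)-f\|_2\le|y|\,\|\nabla f\|_2$ give
\[
\|E\|\le Cb,\qquad \|[f,\Pi]\|_{HS}\le C\|\nabla f\|_2,\qquad \|E-t[f,\Pi]\|_{HS}\le Cb\|\nabla f\|_2 .
\]
For small $b$ the operator $G=1+E\Pi$ is invertible, with $G^{-1}=1+O(b)$. It factors as $G=M(\Pi u^{-1}\Pi+1-\Pi)$, and the second factor commutes with $\Pi$. Thus $M$, a trace class perturbation of the identity, is invertible, and
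\[
M\Pi M^{-1}=G\Pi G^{-1}=\Pi+(1-\Pi)E\Pi G^{-1}\Pi .
\]
In the last step we used that $G$ is the identity on the range of $1-\Pi$. It follows that
\[
\frac d{dt}\log\det M=\tr(fM\Pi M^{-1})=\frac1\pi\int f+tV+O(b\|\nabla f\|_2^2),
\]
where
\[
V=\tr\bigl(\Pi f(1-\Pi)f\Pi\bigr)=\frac1{2\pi^2}\iint\bigl(f(z+y)-f(z)\bigr)^2e^{-|y|^2}\,d^2z\,d^2y .
\]
For real $f$ this is the variance of $\sum f(x)$, which proves \eqref{var}. The increment $f(\cdot+y)-f$ differs from $y\cdot\nabla f$ by at most $C|y|^2\|D^2f\|$ in $L^1$, and both are bounded by $b|y|$. Hence $V=\frac12(f,f)_\nabla+O(b\|D^2f\|)$. Integrate over $t$ and replace $f$ by $-\sqrt2f$.
\end{proof}

The function $k_{t'}-k_t$ is smooth for $t\le t'$, and its derivatives of order $j\ge1$ are $O((t+|z|)^{-j})$. In particular $H^{t'}-H^t$ is a smooth field.

\begin{lemma}\label{grad}
For $1\le t\le t'$, $0\le\tau\le ct$ and $x>0$,
\[
\pr\Bigl(t\sup_{B(z,t)}|\nabla(H^{t'}-H^t)|>x\Bigr)\le Ce^{C\tau^2-\tau x}.
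\]
The same bound holds for $h^{t'}-h^t$ and for $h*\rho_t$.
\end{lemma}

\begin{proof}
Let $f_{\alpha,w}=t^{|\alpha|}\partial^\alpha(k_{t'}-k_t)(\cdot-w)$. By Sobolev's inequality, the variable in question is at most a constant times the average of $|\NN(f_{\alpha,w})|$ over $w\in B(z,t)$ and $1\le|\alpha|\le3$. These functions satisfy $\|\nabla f\|_\infty\le C/t$ and $\|\nabla f\|_2+\|D^2f\|\le C$. Now use Jensen's inequality, \eqref{laplace} and Markov's inequality. The Gaussian case is identical.
\end{proof}

Call a real test function \emph{$N$-tame} if $\|\nabla f\|_2\le N$, $\|D^2f\|\le N$ and $\|\nabla f\|_\infty\le N^{-40}$.

\begin{lemma}\label{couple}
Let $N$ be large and let $f_1,\dots,f_k$ be $N$-tame, with $k\le N$. Then $X$ and $h$ can be coupled so that $\max_i|\NN(f_i)-\WW(f_i)|\le1/N$ with probability at least $1-1/N$.
\end{lemma}

\begin{proof}
Add independent centered Gaussians of variance $N^{-4}$ to the coordinates of $(\NN(f_i))$ and of $(\WW(f_i))$, and let $p,q$ be the resulting densities on $\R^k$. The covariance matrix $\Sigma$ of $q$ has trace at most $N^3$ and eigenvalues at least $N^{-4}$. By \eqref{laplace}, the Laplace transform $\phi$ of $p$ satisfies
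\[
\phi(\zeta)=e^{\zeta\cdot\Sigma\zeta/2}\bigl(1+O(N^{-3})\bigr),\qquad\zeta\in\CC^k,\ |\zeta|\le N^{11}.
\]
Given $|y|\le N^3$, put $a=\Sigma^{-1}y$, so that $|a|\le N^7$, and write
\[
p(y)=(2\pi)^{-k}\int_{\R^k}e^{-(a+it)\cdot y}\phi(a+it)\,dt .
\]
For $|t|\le N^{10}$ the integrand is $1+O(N^{-3})$ times the positive function $e^{-a\cdot\Sigma a/2-t\cdot\Sigma t/2}$, which is the integrand for $q(y)$. For larger $t$ use $|\phi(a+it)|\le\phi(a)e^{-N^{-4}|t|^2/2}$. Relative to $q(y)$, this range contributes at most $e^{-N^{16}/4}N^{CN}$ to either integral. So $p/q=1+O(N^{-3})$ on a set of $q$-measure at least $1-N^{-3}$. Couple the perturbed vectors maximally, and then sample $X$ and $h$ from their conditional laws. The added Gaussians are all smaller than $1/(2N)$ except with exponentially small probability.
\end{proof}

We use two general facts about determinantal processes with Hermitian kernels, both found in \cite{Ly}. They are negatively associated, and they increase stochastically with the kernel in the operator order. The first fact gives a mixing bound, as observed in \cite{PDL}. If the events $E_1,E_2$ depend on $X$ in disjoint bounded sets $V_1,V_2$, then the variables $\#(X\cap V_i)\pm1_{E_i}$ are increasing. Adding the resulting covariance inequalities in pairs yields
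\begin{equation}\label{mix}
|\Cov(1_{E_1},1_{E_2})|\le\int_{V_1}\int_{V_2}|K(z,w)|^2\,d^2z\,d^2w .\end{equation}

\subsection*{The cost of a displacement}

\begin{lemma}\label{transport}
For real $f\in C_c^\infty(\CC)$, let $v=-\nabla f/(2\sqrt2)$ and $\Phi(z)=z+R^{-2}v(z)$. Then the relative entropy of the law of $\Phi(X/R)$ with respect to the law of $X/R$ satisfies
\begin{equation}\label{entropy}
\limsup_{R\to\infty}\,\Ent\bigl(\Phi(X/R)\,\big|\,X/R\bigr)\le\tfrac12(f,f)_\nabla .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_n$ have density proportional to $\prod_{i<j}|z_i-z_j|^2\prod_ie^{-R^2|z_i|^2}$. These points converge in law to $X/R$ as $n\to\infty$. Their intensity $\varrho_n$ is radial and increases to $R^2/\pi$. Their pair intensity is $\varrho_n(z)\varrho_n(w)-|K_n(z,w)|^2$, with $K_n$ a projection kernel.

View $v$ as complex valued and set $q(z,w)=(v(z)-v(w))/(z-w)$. This function is bounded, and $|q|^3$ is integrable. For small $\tau$, the entropy of the points $z_i+\tau v(z_i)$ relative to the points $z_i$ is the expectation of
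\[
-\sum_{i\ne j}\log|1+\tau q(z_i,z_j)|+R^2\sum_i\bigl(|z_i+\tau v(z_i)|^2-|z_i|^2\bigr)-\sum_i\log\det\bigl(1+\tau Dv(z_i)\bigr).
\]
It is nonnegative and vanishes at $\tau=0$, so it has no linear term. Uniformly in $n$, it therefore equals
\[
\tau^2\Bigl(\frac12\,{\rm Re}\iint q^2\varrho_n(z)\varrho_n(w)+R^2\int|v|^2\varrho_n\Bigr)+O(\tau^2R^2+|\tau|^3R^4).
\]
Let $B$ be a centered disk containing the support of $v$. For $z\in B$ the function $(z-w)^{-2}$ has mean zero on every centered circle outside $B$. The double integral may thus be restricted to $B\times B$.

Expand the square and use the Beurling transform $\mathcal Sg(z)=-\frac1\pi\,{\rm p.v.}\!\int g(w)(z-w)^{-2}d^2w$. We have $\mathcal S1_B=0$ in $B$. Also $\mathcal Sv=\bar v$, because $v$ is $\bar\partial$ of a real function. Hence
\[
\iint_{B\times B}q^2=2\pi\int v\,\mathcal Sv=2\pi\int|v|^2 .
\]
Take $\tau=R^{-2}$ and let $n\to\infty$. By lower semicontinuity of entropy we obtain the bound $\frac2\pi\int|v|^2+O(R^{-2})$, and $\frac2\pi\int|v|^2=\frac12(f,f)_\nabla$.
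\end{proof}

\section{The Liouville metric}\label{sec:lqg}

By a \emph{metric} we mean a length metric on $\CC$ that induces the usual topology. We write $d(\cdot,\cdot\,;V)$ for the distance along paths in $V$. For continuous $f$, the metric $e^f\cdot d$ is obtained by weighting length with $e^f$. A metric is \emph{proper} if $d(0,z)\to\infty$ as $z\to\infty$. The additive constant of a free field may be chosen in any way, and $\bar h_r$ denotes the average of $h$ on the circle $|z|=r$.

Consider measurable maps $g\mapsto D_g$ from distributions to metrics with the following properties. In the first three, $g$ is any free field plus a possibly random continuous function.
\begin{itemize}
\item \emph{Locality.} For open $V$, the distance $D_g(\cdot,\cdot\,;V)$ is a.s.\ a function of $g|_V$.
\item \emph{Weyl scaling.} Almost surely $D_{g+f}=e^{\xi f}\cdot D_g$ for all continuous $f$.
\item \emph{Translation invariance.} For each $z$, a.s.\ $D_{g(\cdot+z)}=D_g(\cdot+z,\cdot+z)$.
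\item \emph{Tightness across scales.} For a free field $h$, the laws of $r^{-\xi Q}e^{-\xi\bar h_r}D_h(r\cdot,r\cdot)$, $r>0$, are tight for locally uniform convergence, and their limit points are carried by functions that are positive off the diagonal.
\end{itemize}

\begin{uniq}[{\cite[Theorems 1.2 and 1.9]{GM}}]
Such a map $D$ exists, and for each $r>0$ it satisfies $D_g(r\cdot,r\cdot)=r^{\xi Q}D_{g(r\cdot)}$ a.s. Any other such map agrees a.s.\ with a deterministic multiple of $D$.
\end{uniq}

For an annulus $A$, let $\acr_g(A)$ be the infimum of the $D_g$-lengths of paths joining its boundary circles. Let $\ard_g(A)$ be the infimum over loops in $A$ with nonzero winding number. We quote two estimates.
\begin{itemize}
\item[(E1)] \cite[Section 3]{DFGPS} Let $\bar h_1=0$. For a fixed annulus, $\acr_h(A)$ has all negative moments. For a fixed open square, let $\Delta_i$ be the largest $D_h(\cdot,\cdot\,;S)$-diameter of one of its $4^i$ open dyadic subsquares $S$. Then $\ev\Delta_0<\infty$ and $\pr(\Delta_i>2^{-ci})\le C2^{-ci}$.
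\item[(E2)] \cite[Lemma 3.1]{GMloc} For each $M$ there are $p<1$ and $C$ as follows. Suppose each event $E_i$ has probability at least $p$ and is determined by $h$ modulo constants in $A(z;4^{-i}b,2\cdot4^{-i}b)$. Then at least half of $E_1,\dots,E_k$ occur with probability at least $1-Ce^{-Mk}$.
\end{itemize}

The metric $D_{h^1}$ is a.s.\ proper. Indeed, as $T\to\infty$, scaling gives $\acr_h(A(0;T,2T))=T^{\xi Q+o(1)}$ in probability. A Gaussian union bound gives $h*\rho\le(2+o(1))\log T$ on $B(0,2T)$, and $Q>2$.

\begin{lemma}[Short loops]\label{loops}
For each $M$ there is $C$ such that, for $A=A(z;a,b)$ with $b\ge16a$,
\[
\pr\Bigl(\ard_h(A)>\frac C{\log(b/a)}\,\acr_h(A)\Bigr)\le C(a/b)^M .
\]
\end{lemma}

\begin{proof}
Let $E_i$ be the event that $\ard_h\le C_0\acr_h$ for the $i$th annulus in (E2). Its probability does not depend on $i$ and tends to one as $C_0\to\infty$. Take $k=\lfloor\log_4(b/a)\rfloor$. The first $k$ annuli are disjoint, so their crossing distances add up to at most $\acr_h(A)$. If half of the events occur, one of the corresponding annuli has crossing distance at most $2\acr_h(A)/k$.
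\end{proof}

\subsection*{Convergence of lengths}

For bounded open $V$, put $d^{[V]}(z,w)=\min\{d(z,w),\,d(z,V^c)+d(w,V^c)\}$. This function determines, and is determined by, the lengths of paths in $V$. We say that $d_n\to d$ \emph{locally} if $d_n^{[V]}\to d^{[V]}$ uniformly for every $V$. Locally uniform convergence implies this, and the converse holds when $d$ is proper. Statements like the following are standard; compare \cite[Section 2]{DFGPS}.

\begin{lemma}\label{lengths}
Let $d_n\to d$ locally, and let $f_n\to f$ locally uniformly, the functions being continuous. Fix a compact set and $\ep>0$. For large $n$, every path in that set whose length in one of the metrics $e^{f_n}\cdot d_n$, $e^f\cdot d$ is at most $1/\ep$ is uniformly within $\ep$ of a path with the same endpoints whose length in the other metric is larger by at most $\ep$. In particular $e^{f_n}\cdot d_n\to e^f\cdot d$ locally.
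\end{lemma}

\begin{proof}
Let $z$ range over the compact set. Choose $\ep_1<\ep/2$ so that the oscillation of $f$ on each $B(z,\ep_1)$ is much smaller than $\ep^2$. Choose $\ep_2<\ep_1$ so that $|z-w|\le\ep_2$ implies $d(z,w)\le\frac12d(z,\partial B(z,\ep_1))$. For such pairs $d_n(z,w)\to d(z,w)$ uniformly, and nearly shortest paths in either metric stay in $B(z,\ep_1)$. Cut the given path each time it has moved a distance $\ep_2$. All pieces but the last have length bounded below, so their number is bounded independently of $n$. Replace each piece by a nearly shortest path for the other one of $d_n$ and $d$.
\end{proof}

\subsection*{Predicting a distance from linear statistics}

Let $\ell>0$, let $L$ be large, and set $s=L\ell$. The points of $(\ell/L)\Z^2$ are called \emph{sites}. Two sites form a \emph{pair} $(u,v)$ if $\ell/4\le|u-v|\le3\ell$. Let $S_u\subset S'_u\subset\square_u$ be the open squares centered at $u$ with sides $8\ell$, $16\ell$ and $4s$, and let $A_u=A(u;2\ell/L,\ell/10)$.

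The length $|P|_g$ of a path is its $D_g$-length if $g$ is one of the fields $h^t$, and its length for the element $e^{\xi g}|dz|$ if $g$ is one of the fields $H^t$. We use $\ard_g$ in both cases, and define
\begin{align*}
m_g(u,v)&=\inf\{|P|_g:\ P\subset S_u\text{ joins }\bar B(u,\ell/L)\text{ to }\bar B(v,\ell/L)\},\\
m'_g(u,v)&=\inf\{|P|_g:\ P\subset S'_u\text{ joins }\bar B(u,2\ell/L)\text{ to }\bar B(v,2\ell/L)\}.
\end{align*}

Let $e_1,e_2,\dots$ be the Dirichlet eigenfunctions of $\square_u$, taken as products of sines, extended by zero and normalized by $(e_j,e_j)_\nabla=1$. Let $\omega_1^2\le\omega_2^2\le\cdots$ be the eigenvalues. Then
\begin{equation}\label{eig}
\|e_j\|_\infty\le2,\qquad\|\nabla e_j\|_\infty\le C/s,\qquad\|D^2e_j\|\le Cs\omega_j .
\end{equation}

\begin{lemma}\label{predict}
There is $\kappa=\kappa(\gamma)$ such that the following holds for large $L$. Let $J\le L^{2\kappa+3}$ be the number of $j$ with $\omega_j\le L^\kappa/\ell$. For each pair $(u,v)$ there is a function $F_{uv}$ on $\R^J$, which is $4$-Lipschitz for the $\ell^1$ norm, such that
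\[
\pr\Bigl(\bigl|\log m_{h^s}(u,v)-F_{uv}\bigl(\WW(e_1),\dots,\WW(e_J)\bigr)\bigr|>1/L\Bigr)\le L^{-300}.
\]
There is a function $F'_{uv}$ with the same properties for $m'$.
\end{lemma}

\begin{proof}
By scaling and translation, take $\ell=1$ and $u=0$. The variables $a_j=\WW(e_j)$ are independent standard Gaussians, and they determine $h^s$ on $S'_0$. By locality $Y=\log m_{h^s}(0,v)$ is a function of them. It is square integrable by (E1).

Increasing $a_j$ by $t$ adds $t(e_j-e_j*\rho_s)$ to $h^s$. Since $\rho$ is radial, this function equals $tc_je_j$ on the closure of $S'_0$, for a constant $|c_j|\le2$. By Weyl scaling $Y$ is $4$-Lipschitz in each coordinate. So is $F_{0v}=\ev(Y\,|\,a_1,\dots,a_J)$. The Gaussian Poincar\'e inequality gives
\begin{equation}\label{poinc}
\ev(Y-F_{0v})^2\le\ev\sum_{j>J}(\partial_jY)^2 .
\end{equation}

Take a minimizing sequence of paths for $m_{h^s}(0,v)$, and let the probability measure $\mu$ be a weak limit point of their normalized length measures. Adding a continuous function $f$ to the field increases $Y$ by at most $\log\int e^{\xi f}d\mu$. Hence $\partial_jY=\xi c_j\int e_j\,d\mu$ wherever the derivative exists.

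The Dirichlet heat kernel of $\square_0$ at time $4^{-i}$ is bounded by the free heat kernel. Therefore
\[
\sum_{2^i<\omega_j\le2^{i+1}}\Bigl(\int e_j\,d\mu\Bigr)^2\le C\iint e^{-4^{i}|z-w|^2/4}\,d\mu(z)\,d\mu(w)\le C\sup_z\mu\bigl(B(z,2^{-i})\bigr).
\]
The length that a path of the minimizing sequence spends in a dyadic subsquare of $S_0$ is at most the internal diameter of that subsquare plus $o(1)$. So the last supremum is at most $C\min(1,\Delta_i/m_{h^s}(0,v))$, where $\Delta_i$ now refers to $h^s$ and $S_0$.

Every competing path crosses $A(0;\frac1{16},\frac18)$. The oscillation of $h-h^s$ on $S'_0$ has Gaussian tails, uniformly in $L$. Thus (E1) bounds the expectation of the minimum by $C2^{-ci}$. Summing over $i$ shows that \eqref{poinc} is at most $CL^{-c\kappa}$, and Chebyshev's inequality gives the claim for large $\kappa$. The proof for $m'$ is the same.
\end{proof}

We abbreviate these predictors as $F_{uv}(\WW)$ and $F'_{uv}(\WW)$. The same functions evaluated at $(\NN(e_j))_{j\le J}$ are written $F_{uv}(\NN)$ and $F'_{uv}(\NN)$. By construction they are covariant under translation, and depend on $\ell$ only through rescaling and an added term $\xi Q\log\ell$.

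\section{Comparison from scale to scale}\label{sec:ind}

Set $\kappa_0=10\kappa+300$ and $\eta=1/(40\kappa_0)$. A \emph{level} is a couple $(\ell,L)$ with $\ell\ge L^{1/\eta}$ and with $L$ larger than a constant depending on $\gamma$. We put $N=L^{\kappa_0}$. The letter $\delta$ stands for $C/\log L$, where $C$ may change from line to line but never depends on the numbers $\Lambda_\pm$ below.

Given $\Lambda_+,\Lambda_->0$, call a site $u$ \emph{good} if for every pair $(u,v)$,
\begin{align}
m'_{H^s}(u,v)+\ard_{H^s}(A_u)&\le\Lambda_+\exp F_{uv}(\NN),\label{up}\\
\exp F'_{uv}(\NN)&\le\Lambda_-\,m_{H^s}(u,v).\label{down}
\end{align}
This event depends only on $X\cap\square_u$, and its probability does not depend on $u$. We say that $\Lambda_\pm$ are \emph{valid} at the level $(\ell,L)$ if that probability is at least $1-L^{-100}$. At any given level some finite constants are valid, because \eqref{up} and \eqref{down} involve finitely many positive finite random variables.

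A field $g$ \emph{shadows} a field $g'$ in a set $V$, with constant $\Lambda$ and precision $\ep$, if every path $P'$ in $V$ is uniformly within $\ep$ of a path $P$ with $|P|_g\le\Lambda|P'|_{g'}$, and $P$ can be taken closed when $P'$ is closed.

\begin{lemma}\label{shadow}
Let $(\ell,L)$ be a level, let $s\le s'\le L^{20}\ell$, and let $W=B(0,L^{20}\ell)$. There is a coupling of $X$ and $h$ in which the following hold with probability at least $1-L^{-200}$.
\begin{itemize}
\item[(a)] We have $\ard_{h^{s'}}(A)<\delta\acr_{h^{s'}}(A)$ for every annulus $A=A(u;a,b)$ with $u$ a site in $2W$, $a\ge\ell/L$ and $L^{1/4}a\le b\le s'/L$.
\item[(b)] Suppose $V\subset W$ and all sites within $\ell$ of $V$ are good. Then $H^{s'}$ shadows $h^{s'}$ in $V$ with constant $(1+\delta)\Lambda_+$, and $h^{s'}$ shadows $H^{s'}$ in $V$ with constant $(1+\delta)\Lambda_-$. The precision is $20\ell$.
\item[(c)] We have $|\NN(f)-\WW(f)|\le1/N$ for each $f$ in a prescribed list of at most $N/2$ functions that are $N$-tame.
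\end{itemize}
\end{lemma}

\begin{proof}
There are at most $L^{43}$ sites in $2W$. For each of them, add to the list in (c) the $J$ eigenfunctions of $\square_u$ and the function $(k_{s'}-k_s)(\cdot-u)$. These are $N$-tame, by \eqref{eig} and the choice of $\eta$. We couple by Lemma \ref{couple}.

By Lemma \ref{grad} we may assume that the gradients of $H^{s'}-H^s$ and $h^{s'}-h^s$ on $3W$ are at most $L^{1/2}/s$, and that the gradient of $h*\rho_{s'}$ is at most $L^{1/2}/s'$. The last bound reduces (a) to the same statement for $h$. Each annulus in (a) contains a concentric one of ratio $L^{1/5}$ whose inner radius has the form $2^i\ell/L$. So (a) follows from Lemma \ref{loops} and a union bound.

By Lemma \ref{predict} and the coupling, we may also assume that $F_{uv}(\NN)$ and $F'_{uv}(\NN)$ are within $2/L$ of $\log m_{h^s}(u,v)$ and $\log m'_{h^s}(u,v)$, for all pairs with $u\in2W$. On each $S'_u$, the fields $H^{s'}-H^s$ and $h^{s'}-h^s$ are within $CL^{-1/2}$ of one and the same constant. Hence a good site $u$ satisfies
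\begin{equation}\label{local}
m'_g(u,v)+\ard_g(A_u)<(1+\delta)\Lambda\,m_{g'}(u,v)
\end{equation}
both for $(g,g',\Lambda)=(H^{s'},h^{s'},\Lambda_+)$ and for $(g,g',\Lambda)=(h^{s'},H^{s'},\Lambda_-)$. In the second case the loop term comes from (a), since every path counted in $m'$ crosses $A_u$.

It remains to deduce shadowing from \eqref{local}. Let $P'$ be a path in $V$. If it stays at distance less than $\ell$ from its starting point, a constant path shadows it. Otherwise cut it each time it has moved a distance $\ell$ from the previous cut. If the endpoints of the last piece are less than $\ell/2$ apart, merge that piece with the one before. We obtain pieces $P'_1,\dots,P'_k$ with endpoints $z_0,\dots,z_k$, where $|z_i-z_{i-1}|\ge\ell/2$ and $P'_i\subset\bar B(z_{i-1},2\ell)$.

Let $u_i$ be a site nearest to $z_i$. Then $(u_{i-1},u_i)$ is a pair and $m_{g'}(u_{i-1},u_i)\le|P'_i|_{g'}$. By \eqref{local} there are a path $\alpha_i$ counted in $m'_g(u_{i-1},u_i)$ and a loop $\beta_i$ winding around $A_{u_{i-1}}$ such that
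\[
|\alpha_i|_g+|\beta_i|_g\le(1+\delta)\Lambda|P'_i|_{g'} .
\]
The path $\alpha_i$ meets both $\beta_i$ and $\beta_{i+1}$. Following arcs of $\alpha_1,\beta_2,\alpha_2,\dots,\alpha_k$ in turn gives the required path. If $P'$ is closed, take $u_k=u_0$ and close the new path along $\beta_1$.
\end{proof}

\begin{proposition}\label{step}
If $\Lambda_\pm$ are valid at the level $(\ell,L)$, then $(1+\delta)\Lambda_\pm$ are valid at the level $(\ell',L')=(L^5\ell,L^{1+\eta})$.
\end{proposition}

\begin{proof}
Note that $(\ell',L')$ is a level. Apply Lemma \ref{shadow} with $s'=L'\ell'$, putting in the list (c) the eigenfunctions used by the site $0$ at the new level.

The disk $B(0,20\ell')$ contains at most $L^{13}$ sites of the old level. By \eqref{mix}, the probability that two of them at distance more than $10s$ are both bad is at most $L^{26}(L^{-200}+e^{-s})$. Outside this event, all bad sites in the disk lie within $10s$ of a single site $z_0$. Then (b) applies in
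\[
V=B(0,19\ell')\setminus B(z_0,20s).
\]

For the rest of the proof, $m$, $m'$, $A_0$ and pairs refer to the new level. We claim that for every pair $(0,v)$,
\begin{equation}\label{claim}
\begin{split}
m'_{H^{s'}}(0,v)+\ard_{H^{s'}}(A_0)&\le(1+\delta)\Lambda_+\,m_{h^{s'}}(0,v),\\
m'_{h^{s'}}(0,v)&\le(1+\delta)\Lambda_-\,m_{H^{s'}}(0,v).
\end{split}
\end{equation}
Let $P$ be a path counted in $m(0,v)$. In passing from $m$ to $m'$ we may move its endpoints by $\ell'/L'\ge L^2s$. If $P\subset V$, its shadow is therefore counted in $m'$.

Suppose instead that $P$ enters $B(z_0,20s)$. Call an endpoint of $P$ \emph{far} if it lies outside $B(z_0,2Ls)$. At least one endpoint is far. From each far endpoint, follow $P$ until it first hits $\bar B(z_0,20s)$. This gives one or two subpaths lying in $V$. If there is only one, its shadow is already counted in $m'$.

If there are two, then they and their shadows all cross the annulus $A_*=A(z_0;40s,Ls)$, which lies in $V$. For the first inequality in \eqref{claim}, join the two subpaths along a loop in $A_*$ given by (a), and shadow the resulting path. For the second, shadow the two subpaths, and join the shadows along such a loop. In both cases the loop increases the $h^{s'}$-length by a factor of at most $1+\delta$.

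To bound the loop term, consider the annuli $A(0;a,L^{1/4}a)$ for $a=4\ell'/L'$ and for $a=L^{1/2}\ell'/L'$. Both lie well inside $A_0$, both are crossed by $P$, and at least one of them lies in $V$. By (a), that one contains a loop around $0$ of $h^{s'}$-length at most $\delta|P|_{h^{s'}}$. Its shadow lies in $A_0$ and has the same winding number. This proves \eqref{claim}.

Finally, Lemma \ref{predict} at the new level and (c) let us replace the Gaussian distances in \eqref{claim} by $\exp F_{0v}(\NN)$ and $\exp F'_{0v}(\NN)$, at the cost of a factor $e^{2/L'}$. The total probability discarded is less than $L^{-170}$, which is at most $(L')^{-100}$.
\end{proof}

\section{Tightness}\label{sec:tight}

Let $\theta=\eta/10$. Iterating the last proposition gives a comparison at all large scales.

\begin{corollary}\label{all}
Let $\Lambda_\pm$ be valid at a level $(\ell_0,L_0)$, and put $\Lambda^*_\pm=e^{C/\log L_0}\Lambda_\pm$, with $C$ a suitable constant depending on $\gamma$. For each large $R$ there is a coupling of $X$ and $h$ with the following properties as $R\to\infty$. With probability tending to one, $H^R$ shadows $h^R$ with constant $\Lambda_+^*$ and $h^R$ shadows $H^R$ with constant $\Lambda^*_-$, in $B(0,R^{1+\theta})$ and with precision $R^{1-\theta}$. For each $f\in C_c^\infty$, the difference $\NN(f(\cdot/R))-\WW(f(\cdot/R))$ tends to zero in probability.
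\end{corollary}

\begin{proof}
Let $\ell_{k+1}=L_k^5\ell_k$ and $L_{k+1}=L_k^{1+\eta}$. Then $\sum_k1/\log L_k\le C/\log L_0$, which bounds the total loss in Proposition \ref{step}. Choose $k$ with $\ell_{k+1}\le R<\ell_{k+2}$, so that $L_k^5\ell_k\le R\le L_k^{13}\ell_k$. Since $\log\ell_k\sim(5/\eta)\log L_k$, we have $L_k\ge R^\theta$ for large $R$.

Apply Lemma \ref{shadow} at the level $(\ell_k,L_k)$, with $s'=R$. All sites in $2W$ are good with probability at least $1-L_k^{-57}$. For the last assertion, put in the list (c) the dilates of a slowly growing initial segment of a dense sequence in $C_c^\infty$, and use \eqref{var}.
\end{proof}

Shadowing moves the endpoints of a path. To return to them we need a bound on all short distances.

\begin{lemma}\label{short}
For each $T$, the supremum of $d_R(z,w)$ over $z,w\in B(0,T)$ with $|z-w|\le R^{-\theta}$ tends to zero in probability.
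\end{lemma}

\begin{proof}
We work in unscaled coordinates. Let $I$ be a large integer and $\zeta=(1-\theta)/I$. Put $t_0=(\log R)^{1/4}$ and $t_i=R^{i\zeta}$ for $1\le i\le I$. All statements below hold with probability tending to one.

For $t=t_i$, the estimate \eqref{laplace} gives $\ev e^{2(H^R-H^t)(z)}\le(R/t)^2R^{o(1)}$. Take a union bound over the points of $t\Z^2$, and interpolate using Lemma \ref{grad} with $\tau=(\log R)^{1/8}$. This gives
\begin{equation}\label{max}
\sup_{B(0,2TR)}(H^R-H^{t_i})\le2\log(R/t_i)+\zeta\log R,\qquad0\le i\le I .
\end{equation}
Since $k_t\ge0$, we always have $H^t\le Ct^2$. The case $i=0$ thus shows that $H^R\le(2+2\zeta)\log R$ on the same disk.

Now let $t=t_i$ with $i\ge1$. Call $x\in t\Z^2$ \emph{open} if $A(x;0.6t,0.9t)$ contains a loop around $x$ of $H^t$-length at most $R^\zeta t^{\xi Q}$. The loops of adjacent open vertices intersect. By Corollary \ref{all} at the scale $t$, the probability $p$ that a vertex is closed tends to zero.

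Openness depends only on $X\cap B(x,2t)$. So by \eqref{mix}, any given $q=\lceil\log R\rceil$ vertices are all closed with probability at most $p^{q/100}+e^{-t}$. By counting paths, we find that $B(0,2TR)$ contains no self-avoiding path of $q$ closed vertices, diagonal steps being allowed.

Let $a_i=t_i\log^2R$ and $z\in B(0,TR)$. By planar duality, $t_i\Z^2$ has an open circuit around $z$ in $A(z;a_i,2a_i)$. For $i<I$ it also has an open path across $A(z;a_i/2,3a_{i+1})$. The attached loops, at most $R^{3\zeta}$ in number, form a connected set $\Gamma_i(z)$ surrounding $z$, and $\Gamma_i(z)$ meets $\Gamma_{i+1}(z)$. By \eqref{max}, the total $H^R$-length of $\Gamma_i(z)$ is at most
\[
R^{5\zeta}\,t_i^{\xi Q}(R/t_i)^{2\xi}\le R^{\xi Q+5\zeta-\theta\xi(Q-2)} .
\]
A straight segment joins $z$ to $\Gamma_1(z)$ at a cost of at most $R^{2\xi+4\zeta}$. If $|z-w|\le R^{1-\theta}=t_I$, then $\Gamma_{I-1}(w)$ meets $\Gamma_I(z)$. Since $Q>2$, the resulting path from $z$ to $w$ has length $o(R^{\xi Q})$ when $I$ is large.
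\end{proof}

\begin{proposition}\label{tight}
The pairs $(\NN_R,d_R)$ are tight as $R\to\infty$. Every limit point has the form $(\WW,d)$, where $\WW$ is the noise of a free field $h$ and $d$ is a proper metric. For any $\Lambda^*_\pm$ as in Corollary \ref{all},
\begin{equation}\label{bilip}
D_{h^1}/\Lambda^*_-\le d\le\Lambda^*_+D_{h^1}.
\end{equation}
\end{proposition}

\begin{proof}
The noises are tight by \eqref{var}. Use the coupling of Corollary \ref{all}, rescale the free field by $R$, and write $D=D_{h^1}$ for the rescaled metric. Fix $T$. Since $D$ is proper, for large $T'$ it is very likely that $D(B(0,T),\partial B(0,T'))$ exceeds the $D$-diameter of $B(0,T)$. We claim that then, uniformly in $z,w\in B(0,T)$ and in probability,
\[
D(z,w)/\Lambda^*_--o(1)\le d_R(z,w)\le\Lambda^*_+D(z,w)+o(1).
\]
For the upper bound, shadow a $D$-geodesic and correct its endpoints by Lemma \ref{short}. For the lower bound, take any path from $z$ to $w$, stop it if it reaches $\partial B(0,T')$, shadow it, and use the continuity of $D$.

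The upper bound and the triangle inequality give tightness. The law of $(\WW,D)$ does not depend on $R$, and $\NN_R-\WW\to0$, so \eqref{bilip} holds in the limit. In particular $d$ is proper and induces the usual topology. Approximate $d_R$-midpoints stay in compact sets, so $d$ has midpoints and is a geodesic metric.
\end{proof}

\section{Identification of the limit}\label{sec:ident}

Fix a limit point $(\WW,d)$. The noise $\WW$ determines $h$ modulo constants, and we let $\nu_h$ be the conditional law of $d$ given $\WW$. For a function $f$ we write $f^s=f-f*\rho_s$.

\begin{lemma}\label{shift}
For each real $f\in C_c^\infty$, almost surely $\nu_{h+f}$ is the image of $\nu_h$ under $d\mapsto e^{\xi f^1}\cdot d$.
\end{lemma}

\begin{proof}
Let $v$ and $\Phi$ be as in Lemma \ref{transport}. Write $H=H^R(R\,\cdot)$. Let $\tilde\NN_R$, $\tilde H$ and $\tilde d_R$ be the objects built from $\Phi(X/R)$ in place of $X/R$. By \eqref{var}, the counting measure of $X/R$ divided by $R^2$ converges vaguely in probability to $d^2x/\pi$. Therefore
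\[
\tilde\NN_R(g)-\NN_R(g)\to-\frac{\sqrt2}\pi\int\nabla g\cdot v=(f,g)_\nabla .
\]
Since $|D^2k_1(x)|\le C|x|^{-2}$ and $v$ is Lipschitz, we also have, uniformly in $z$ and in probability,
\[
\tilde H(\Phi(z))-H(z)=-\frac{\sqrt2}{R^2}\sum_{x\in X/R}\nabla k_1(x-z)\cdot\bigl(v(x)-v(z)\bigr)+o(1).
\]
The summand is bounded, compactly supported in $(x,z)$ and continuous off the diagonal. So the right side converges uniformly, in probability, to $(f,k_1(\cdot-z))_\nabla=f^1(z)$. The map $\Phi$ tends to the identity in $C^1$. By Lemma \ref{lengths}, along our subsequence,
\[
(\tilde\NN_R,\tilde d_R)\Rightarrow\bigl(\WW+(f,\cdot)_\nabla,\ e^{\xi f^1}\cdot d\bigr).
\]

Relative entropy decreases under maps and is lower semicontinuous. By \eqref{entropy}, the law on the right therefore has entropy at most $\frac12(f,f)_\nabla$ relative to the law of $(\WW,d)$. By the Cameron--Martin formula, the first marginals alone account for exactly this amount. The chain rule now shows that the two conditional laws of the metric given the noise coincide.
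\end{proof}

We shall use a standard fact about Gaussian measures. If a measurable function of $\WW$ is a.s.\ unchanged by each shift $h\mapsto h+f$ with $f$ in a linear space $E$, then it is a function of the variables $\WW(g)$ with $g\perp E$.

\begin{lemma}\label{meas}
The metric $d$ is almost surely a function of $\WW$.
\end{lemma}

\begin{proof}
We first show that the $d^{[V_i]}$ are conditionally independent given $\WW$ when $V_1,\dots,V_k$ are disjoint bounded open sets. By exhaustion we may assume that they are more than $7s$ apart, for some $s>0$. Let $U_i$ be the $3s$-neighborhood of $V_i$, and put
\[
Y_i=\bigl(e^{\xi(h^s-h^1)}\cdot d\bigr)^{[V_i]} .
\]
By Lemma \ref{lengths}, $Y_i$ is the limit of the corresponding object for the field $H^{sR}$. Hence $(Y_i,\WW|_{U_i})$ is a limit of functions of $X\cap RU_i$. By \eqref{mix} these $k$ pairs are independent.

Let $U$ be the union of the $2s$-neighborhoods of the $V_i$, and let $E$ consist of the $f\in C_c^\infty$ that are harmonic in $U$. For these, $f^s=0$ on each $V_i$. By Lemma \ref{shift}, the conditional law of $(Y_i)$ given $\WW$ is invariant under shifts from $E$.

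If $\varphi\in C_c^\infty(\CC\setminus\bar U)$ has integral zero, then $\varphi*\log|\cdot|$ lies in the closure of $E$, as one sees by cutting it off near infinity. So every $g\perp E$ is constant outside $\bar U$, and $\WW(g)$ is determined by the $\WW|_{U_i}$. The conditional law of $(Y_i)$ given $\WW$ thus equals its conditional law given $(\WW|_{U_i})_i$, which is a product. This proves the conditional independence.

We finish with an argument from \cite{GMloc}. Condition on $\WW$, fix $z,w$, and choose measurably a $d$-geodesic between them, with length measure $\mu$. By \eqref{bilip}, it lies in a fixed compact set and has bounded length. By Fubini's theorem there is a square grid of any given mesh $\ep$ whose lines a.s.\ have $\mu$-measure zero.

Suppose that $d'$ also satisfies \eqref{bilip}, and that $d'^{[S]}=d^{[S]}$ for all open grid squares $S$ except possibly $S_0$. Measuring the geodesic in $d'$ gives
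\[
d'(z,w)\le d(z,w)+\Lambda_+^*\Lambda_-^*\,\mu(S_0).
\]
The last term is absent if there is no exceptional square. Applied to two conditionally independent copies given all the $d^{[S]}$, this shows that $d(z,w)$ is a function of the independent variables $d^{[S]}$. Applied after resampling one of them, it gives by the Efron--Stein inequality
\[
\Var d(z,w)\le(\Lambda_+^*\Lambda_-^*)^2\,\ev\sum_S\mu(S)^2\le(\Lambda_+^*\Lambda_-^*)^2\,\ev\bigl[d(z,w)\max_S\mu(S)\bigr].
\]
Now $\mu(S)$ is at most $\Lambda^*_+$ times the $D_{h^1}$-diameter of $S$. So the right side tends to zero with $\ep$.
\end{proof}

The uniqueness theorem asks for Weyl scaling under all continuous functions at once, whereas Lemma \ref{shift} gives it for one smooth function at a time. The next proof bridges this gap.

\begin{proposition}\label{ident}
There is a deterministic $\lambda\in(0,\infty)$ such that $d=\lambda D_{h^1}$ a.s.
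\end{proposition}

\begin{proof}
Write $d=d(h)$ and $\Theta(h)=e^{\xi h*\rho}\cdot d(h)$. By Lemma \ref{shift}, $\Theta(h+f)=e^{\xi f}\cdot\Theta(h)$ a.s.\ for each $f\in C_c^\infty$. The same holds for constants by definition.

Let $\phi_\ep$ be a centered stationary Gaussian field, independent of $h$, whose spectral density is $1-\hat\rho_\ep^{\,2}$ times that of the free field. Then $g_\ep=h*\rho_\ep+\phi_\ep$ is again a free field, and $g_\ep\to h$ in probability as $\ep\to0$. The noise of $g_\ep$ has a fixed law, so Lusin's theorem gives $d(g_\ep)\to d(h)$ in probability. By Lemma \ref{lengths}, $\Theta(g_\ep)\to\Theta(h)$ locally, almost surely along some sequence $\ep_j\to0$.

The metric $M_\ep=e^{-\xi h*\rho_\ep}\cdot\Theta(h*\rho_\ep+\phi_\ep)$ is a.s.\ unchanged when a constant or a function in $C_c^\infty$ is added to $h$. It is therefore a function of $\phi_\ep$ alone. By Fubini's theorem we may freeze the fields $\phi_{\ep_j}$. This yields \emph{deterministic} metrics $M_j$ such that
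\[
e^{\xi h*\rho_{\ep_j}}\cdot M_j\to\Theta(h)\qquad\text{locally, almost surely.}
\]

For any distribution $g$, define $\tilde D_g$ to be the local limit of $e^{\xi g*\rho_{\ep_j}}\cdot M_j$ when this limit exists, and the Euclidean metric otherwise. If the limit exists for $g$, then by Lemma \ref{lengths} it exists for $g+f$ for every continuous $f$, and equals $e^{\xi f}\cdot\tilde D_g$. This is Weyl scaling. Locality is clear from the formula. Translation invariance follows from Weyl scaling, the identity $\tilde D_h=\Theta(h)$, and the stationarity of $(\WW,d)$. Tightness across scales follows from \eqref{bilip} and the same property of $D$. By the uniqueness theorem $\Theta(h)=\lambda D_h$, which is the claim.
\end{proof}

\section{The constant, and finite matrices}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{infinite}]
By Propositions \ref{tight} and \ref{ident}, it remains to show that $\lambda$ does not depend on the subsequence. Suppose that $\lambda$ arises along $R_j\to\infty$. Fix a large $L$ and consider the site $0$ at the levels $(R_j,L)$.

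By \eqref{var} and approximation, the variables $\NN_{R_j}(e)$, for the finitely many rescaled eigenfunctions $e$ involved, converge jointly with $(\NN_{R_j},d_{R_j})$. By Skorokhod's theorem we may take all this convergence to be almost sure. Apply Lemma \ref{lengths} with the weights $\xi(H^{LR_j}-H^{R_j})(R_j\,\cdot)$. For every pair $(0,v)$ it gives
\begin{align*}
\limsup_j R_j^{-\xi Q}\bigl(m'_{H^{LR_j}}+\ard_{H^{LR_j}}(A_0)\bigr)&\le\lambda\bigl(m_{h^L}+\ard_{h^L}(A_0)\bigr),\\
\liminf_j R_j^{-\xi Q}\,m_{H^{LR_j}}&\ge\lambda\,m'_{h^L}.
\end{align*}
Here the left sides are taken with $\ell=R_j$ and the right sides with $\ell=1$.

By Lemmas \ref{predict} and \ref{shadow}(a), with probability at least $1-2L^{-200}$ we have $\ard_{h^L}(A_0)\le\delta\,m_{h^L}$, and all the $\log m_{h^L}$ and $\log m'_{h^L}$ are within $1/L$ of their predictors. Hence, for large $j$, the constants
\[
\Lambda_+=(1+\delta)\lambda,\qquad\Lambda_-=(1+\delta)/\lambda
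\]
are valid at the level $(R_j,L)$. By \eqref{bilip}, the constant $\lambda'$ of any other subsequence satisfies $|\log(\lambda'/\lambda)|\le C/\log L$. Let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $R=\sqrt n$ and $s=(1-r)/4$. The eigenvalues multiplied by $R$ form a determinantal process whose kernel projects onto a subspace of the range of $\Pi$. So they can be realized as a subset of $X$. The intensity of the missing points at $z$ is $\pi^{-1}\pr({\rm Poisson}(|z|^2)\ge n)$, which is exponentially small in $n$ for $|z|\le(1-s)R$. With probability tending to one, therefore,
\begin{equation}\label{split}
h_n=H^{sR}(R\,\cdot)+h_n*\rho_s+o(1)\qquad\text{uniformly on }(r+s)\UU .
\end{equation}

For a projection kernel $K_n$, the variance of a linear statistic is $\frac12\iint|f(z)-f(w)|^2|K_n|^2$. For Lipschitz $f$ this is at most ${\rm Lip}(f)^2$ times the variance of the trace, which is one. Thus $h_n$ is tight as a distribution on $\UU$. By \cite{RV} it converges in law to $h$, which we extend to a whole-plane free field.

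Pass to a subsequence along which $(h_n,\NN_R,d_R)$ converges, almost surely by Skorokhod's theorem. By Theorem \ref{infinite}, the last two limits are the noise of a free field $g$ and the metric $\lambda D_{g^1}$. The limit of \eqref{split} reads $h=g^s+h*\rho_s$ on $(r+s)\UU$. By locality, applied to a mixture of these two fields, they assign the same lengths to paths in that disk.

Now apply Lemma \ref{lengths} to \eqref{split}. For every $r'\in(r,r+s)$ we get, locally uniformly on $r\UU\times r\UU$,
\[
\lambda D_h(\cdot,\cdot\,;r'\UU)-o(1)\le R^{1-\xi Q}\,\mathsf d_n\le\lambda D_h(\cdot,\cdot\,;r\UU)+o(1).
\]

It remains to let $r'\downarrow r$. Let $p(z,w,r)$ be the probability that the monotone function $r'\mapsto D_h(z,w;r'\UU)$ is not right continuous at $r$. For fixed $z,w$ it vanishes for almost every $r$. By scaling, $p(z,w,r)=p(z/r,w/r,1)$. So for every $r$ it vanishes for almost every $(z,w)$. The functions $D_h(\cdot,\cdot\,;r'\UU)$, $r'>r$, are locally equicontinuous on $r\UU\times r\UU$, since they are distances bounded by $D_h(\cdot,\cdot\,;r\UU)$. Hence they converge to it locally uniformly, almost surely.
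\end{proof}

\begin{proof}[Proof of Corollary \ref{brown}]
For $\gamma=\sqrt{8/3}$ we have $\xi=1/\sqrt6$ and $\xi Q=5/6$. The function $\ev\log|p_n|$ is radial, and its Laplacian on $r\UU$ is $2n+o(1)$. The variable $n^n|p_n(0)|^2$ is distributed as a product of independent gamma variables with parameters $1,\dots,n$, which gives $\ev\log|p_n(0)|=-\frac n2+\frac14+o(1)$. So, uniformly on $r\UU$,
\[
\ev\log|p_n(z)|=\frac n2(|z|^2-1)+\frac14+o(1),
\]
and the corollary follows from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHM} Y. Ameur, H. Hedenmalm and N. Makarov. Random normal matrices and Ward identities. \emph{Ann. Probab.} 43 (2015).

\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23 (2019).

\bibitem{BDHK} P. Bourgade, G. Dubach, L. Hartung and A. Keles. Fisher--Hartwig asymptotics for non-Hermitian normal matrices. Preprint (2025).

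\bibitem{BF} P. Bourgade and H. Falconet. Liouville quantum gravity from random matrix dynamics. arXiv:2206.03029.

\bibitem{BD} J. Breuer and M. Duits. The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles. \emph{Adv. Math.} 265 (2014).

\bibitem{CFG} Y. Cai, X. Fang and F. Guo. Critical characteristic-polynomial chaos for complex iid matrices. arXiv:2611.01794.

\bibitem{CES} G. Cipolloni, L. Erd\H{o}s and D. Schr\"oder. Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices. \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{CL} G. Cipolloni and B. Landon. Gaussian multiplicative chaos for i.i.d.\ matrices. arXiv:2605.29962.

\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132 (2020).

\bibitem{DGdim} J. Ding and E. Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374 (2020).

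\bibitem{DGconst} J. Ding and E. Gwynne. Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity. \emph{Sci. China Math.} 66 (2023).

\bibitem{DGreg} J. Ding and E. Gwynne. Regularity and confluence of geodesics for the supercritical Liouville quantum gravity metric. \emph{Probab. Math. Phys.} 5 (2024).

\bibitem{DK} H. von Dreifus and A. Klein. A new proof of localization in the Anderson tight binding model. \emph{Comm. Math. Phys.} 124 (1989).

\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer and X. Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem{GMloc} E. Gwynne and J. Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70 (2020).

\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).

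\bibitem{La} G. Lambert. Maximum of the characteristic polynomial of the Ginibre ensemble. \emph{Comm. Math. Phys.} 378 (2020).

\bibitem{LLZ} G. Lambert, T. Lebl\'e and O. Zeitouni. Law of large numbers for the maximum of the two-dimensional Coulomb gas potential. arXiv:2303.09912.

\bibitem{LS} T. Lebl\'e and S. Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{Ly} R. Lyons. Determinantal probability: basic properties and conjectures. \emph{Proceedings of the ICM, Seoul 2014}, Vol.\ IV.

\bibitem{MS} J. Miller and S. Sheffield. Liouville quantum gravity and the Brownian map I, II. \emph{Invent. Math.} 219 (2020); \emph{Ann. Probab.} 49 (2021).

\bibitem{PDL} A. Poinas, B. Delyon and F. Lavancier. Mixing properties and central limit theorem for associated point processes. \emph{Bernoulli} 25 (2019).

\bibitem{RV} B. Rider and B. Vir\'ag. The noise in the circular law and the Gaussian free field. \emph{Int. Math. Res. Not.} (2007).

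\bibitem{Sh} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270 (2016).

\end{thebibliography}
\end{document}
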